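# Symmetric spaces need not be primary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a reflexive symmetric function space on $[0,1]$, and a reflexive Banach space with a symmetric basis, that are not primary. We also construct a complemented subspace of a uniformly convex space with an unconditional basis that has no unconditional basis, and is not isomorphic to any Banach lattice.

## 1. Introduction

Astashkin [A] introduced the multiplicator $M(X)$ of a symmetric (rearrangement-invariant) space $X$ on $[0,1]$. It consists of the functions $x$ such that $x\otimes y\in X([0,1]^2)$ for all $y\in X$. One of his two stated motives was the use of tensor products in the isomorphic theory of symmetric spaces [JMST, LT2]. A basic question of that theory is whether a separable symmetric space must be *primary*: does $X=Y\oplus Z$ force $Y\simeq X$ or $Z\simeq X$?

**Previous results.**

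* A separable symmetric space on $[0,1]$ is primary if its Boyd indices satisfy $0<\alpha_X\le\beta_X<1$. This is due to Alspach, Enflo and Odell; see [AEO] and [LT2, Theorem 2.d.11]. By [A, Corollary 1.7], the hypothesis says exactly that $M(X)\ne L_\infty$ and $M(X')\ne L_\infty$.
* With no hypothesis on the indices, Lechner and Speckhofer [LS] proved that the identity factors through $T$ or $I-T$ for every operator $T$. So one summand always contains a complemented copy of $X$.
* For spaces with a symmetric basis, the last conclusion is due to Casazza and Lin [CL], who deduced primariness in special cases. See also [LT1, §3.b] and the recent paper of Acuaviva and Kania [AK].
* It is an old problem whether a complemented subspace of a space with an unconditional basis has an unconditional basis [LT1, Problem 1.d.5]. De Hevia, Martínez-Cervantes, Salguero-Alarcón and Tradacete [HMST], building on work of Plebanek and Salguero-Alarcón, found a complemented subspace of a Banach lattice that is not isomorphic to a lattice. Their example is nonseparable. I know of no earlier separable example.

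We answer both questions negatively, for real and for complex scalars.

**Theorem A.** *Let $\Omega$ be $[0,1]$, $(0,\infty)$ or $\mathbb N$. There is a separable reflexive symmetric space $X$ on $\Omega$, with $L_{2,1}\subset X\subset L_2$, which is not primary. More precisely, $X=W\oplus X_1$, where $W$ is not isomorphic to any Banach lattice, and $X_1$ contains a complemented copy of $X$ but is not isomorphic to $X$. For $\Omega=\mathbb N$, the unit vectors form a $1$-symmetric basis of $X$.*

**Theorem B.** *For every $\varepsilon>0$ there are a uniformly convex Banach space with a $1$-unconditional basis and a projection on it, of norm less than $1+\varepsilon$, whose range is not isomorphic to any Banach lattice. In particular, the range has no unconditional basis.*

**Corollary C.** *Neither of the two hypotheses $M(X)\ne L_\infty$ and $M(X')\neq L_\infty$ can be dropped from the Alspach–Enflo–Odell theorem, even for reflexive $X$.*

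The catalogue of primary spaces in [AK] has an entry "reflexive spaces with symmetric basis", credited to Y.-H. Lin (1992). I have not seen that paper. Theorem A contradicts the entry if it is read as asserting that all such spaces are primary. The factorisation property recorded there is unaffected.

**Method and credits.** Section 2 gives a finite-dimensional obstruction. It is a version of the Bott index of almost commuting matrices, which also obstructs localized Wannier bases [V, HL]. Section 3 uses Maurey–Rosenthal coding [MR], in the spirit of [GM], to make every operator respect a prescribed family of weighted Hilbert norms. This gives Theorem B. We then place the resulting lattice in a symmetric space at lacunary scales, following the idea of Lindenstrauss and Davis (see [LT1, §3.b]). Different scales carry incomparable Lorentz-type norms, and this turns the obstruction into a Fredholm index.

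We use complex scalars. All our spaces and projections are invariant under conjugation. An isomorphism between real parts can be complexified, so the real statements follow. The symbol $\mathbb E$ denotes the average over independent signs $\epsilon_i$.

## 2. A finite-dimensional obstruction

Let $\mathcal P_k$ be the space of homogeneous holomorphic polynomials of degree $k$ on $\mathbb C^3$. Its dimension is $\delta_k=\binom{k+2}2$. For the normalized measure on the unit sphere, the monomials are orthogonal and
$$\int|z^\alpha|^2=\frac{2\,\alpha!}{(|\alpha|+2)!}.$$
This formula has three consequences:

* the reproducing kernel of $\mathcal P_k$ is $\delta_k\langle z,w\rangle^k$;
* $\int|\langle z,w\rangle|^{2j}\,dw=1/\delta_j$;
* for $h\in\mathcal P_{k+1}$, the orthogonal projection of $\bar z_bh$ onto $\mathcal P_k$ is $\partial_bh/(k+3)$.

From now on $k$ is a positive multiple of $4$, called a *level*. By Carathéodory's theorem, there is a probability measure on the sphere, with finite support $V_k$, that integrates exactly all polynomials in $z,\bar z$ of degree at most $2k+2$. Let $H_k=L_2(V_k)$, with the orthonormal basis $(e_v)_{v\in V_k}$ of normalized indicators of points. Put
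$$G_k=\mathcal P_k\oplus\overline{\mathcal P_k}\subset H_k,\qquad d=\dim G_k=2\delta_k .$$
The orthogonal projection $P_k$ onto $G_k$ has the real kernel $2\delta_k\operatorname{Re}\langle z,w\rangle^k$.

Let $q(z)=(z_a\bar z_b)_{a,b\le3}$, a rank-one orthogonal projection on $\mathbb C^3$. The *weights of level $k$* are the finitely many functions
$$\omega=\exp\big(\sqrt k\,(\pm f-1)\big):V_k\to(0,1],\qquad f\in\{\operatorname{Re}q_{ab},\ \operatorname{Im}q_{ab}\}.$$
One of them is constant, since $\operatorname{Im}q_{11}=0$.

Functions on $V_k$ act by multiplication on any $\ell_2$-sum $\mathcal Y=\bigoplus_{v\in V_k}\mathcal Y_v$ of Banach spaces, for instance on $H_k$. Thus $q$ acts as a contractive projection on the $\ell_2$-sum $\mathcal Y^3$. Operators on $\mathcal Y$ act on $\mathcal Y^3$ coordinatewise. Let $\tilde q=P_kq|_{G_k^3}$.

**Lemma 1.** (a) *$\|\omega P_k\omega^{-1}\|\le 87$ for every weight $\omega$.*

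(b) *There is an orthogonal projection $\Pi$ on $G_k^3$, of rank $d+1$, with $\|\tilde q-\Pi\|\le2/(k+3)$.*

*Proof.* (a) Put $t=|\langle z,w\rangle|^2$. Then $|f(z)-f(w)|\le\|q(z)-q(w)\|=\sqrt{1-t}$. Also
$$t^{k/4}e^{\sqrt{k(1-t)}}\le e^{-k(1-t)/4+\sqrt{k(1-t)}}\le e .$$
So the kernel of $\omega P_k\omega^{-1}$ is bounded in modulus by the polynomial $2e\delta_kt^{k/4}$. Schur's test gives the bound $2e\delta_k/\delta_{k/4}\le32e<87$.

(b) By invariance of the spherical measure under $z\mapsto e^{it}z$, the self-adjoint operator $\tilde q$ preserves $\mathcal P_k^3$ and its conjugate. For $u\in\mathcal P_k^3$, write $z\cdot u=\sum z_bu_b$. The third consequence above gives
$$\tilde qu=\frac{u+z\operatorname{div}u}{k+3},\qquad \tilde q\bar u=\frac{\overline{\nabla(z\cdot u)}}{k+3}.$$
By Euler's identity, the maps $u\mapsto z\operatorname{div}u/(k+2)$ and $\bar u\mapsto\overline{\nabla(z\cdot u)}/(k+1)$ are idempotents, of ranks $\delta_{k-1}$ and $\delta_{k+1}$. They are self-adjoint because $\tilde q$ is. Let $\Pi$ be their direct sum, and note that $\delta_{k-1}+\delta_{k+1}=2\delta_k+1$. ∎

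**Lemma 2.** *Let $S$ be an operator on $\mathcal Y$ and let $c>0$. If $\|\omega^cS\omega^{-c}\|\le M$ for all weights $\omega$, then $\|[q,S]\|\le6M/(c\sqrt k)$.*

*Proof.* For $f$ as above, the norm of the entire function $\xi\mapsto e^{\xi f}Se^{-\xi f}$ depends only on $\operatorname{Re}\xi$. It is at most $M$ when $\operatorname{Re}\xi=\pm c\sqrt k$. The three lines theorem and Cauchy's estimate at $0$ give $\|[f,S]\|\le M/(c\sqrt k)$. Apply this to the entries of $q$. ∎

## 3. The lattice $E$

Assign a level $k(i)$ to each $i\in\mathbb N$, so that every level occurs infinitely often. We consider sequences $a=(a(i))_i$ with *blocks* $a(i)\in H_{k(i)}$. Their scalar coordinates $a_s$ are indexed by the pairs $s=(i,v)$ with $v\in V_{k(i)}$. Lattice operations refer to these coordinates.

Let $a^*$ be the decreasing rearrangement of the block norms $\|a(i)\|$. With $\mathbb D=\{1,2,4,\dots\}$, put
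$$\nu_t(a)=t^{-1/4}\sum_{h\le t}a^*(h)\quad(t\in\mathbb D),\qquad \|a\|_\circ=\Big(\sum_{t\in\mathbb D}\nu_t(a)^4\Big)^{1/4}.$$
We use the same notation for scalar sequences.

Choose a list $(k_\ell,\omega_\ell)_{\ell\ge1}$ in which each pair consisting of a level and a weight of that level occurs infinitely often. Put $m_\ell=256^\ell$ and $\mathbb L=\{2^{h^2}:h\ge1\}$.

Consider the strings $(\ell;A_1,\dots,A_j)$, where $j\ge0$ and $A_1<\dots<A_j$ are nonempty finite subsets of $\mathbb N$. To these strings assign pairwise disjoint infinite sets $\Sigma(\ell;A_1,\dots,A_j)\subset\mathbb L$, with minimum at least $\max A_j$ when $j\geq1$.

An *$\ell$-special sequence* is a sequence $\gamma=(A_1<\dots<A_{m_\ell})$ of sets of indices of level $k_\ell$ such that
$$|A_j|\in\Sigma(\ell;A_1,\dots,A_{j-1})\quad\text{for every }j.$$
Thus the number $|A_j|$ determines $\ell$, $j$ and $A_1,\dots,A_{j-1}$. In particular, the sizes occurring in $\gamma$ are distinct. Define
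$$\nu_{A,\omega}(a)=|A|^{-1/4}\sum_{i\in A}\|\omega a(i)\|,\qquad N_\ell(a)=\sup_{\gamma\ \ell\text{-special}}\Big(\sum_j\nu_{A_j,\omega_\ell}(a)^2\Big)^{1/2},$$
$$\|a\|_E^2=\|a\|_\circ^2+\sum_\ell4^{-\ell}N_\ell(a)^2 .$$
Let $E$ be the space on which this norm is finite. We have $\nu_{A,\omega}\le\nu_{|A|}$ and $\ell_1\subset E\subset\ell_2$. By Cauchy–Schwarz, every $\ell$-special sequence satisfies
$$\sum_j\nu_{A_j,\omega_\ell}(a)\le32^\ell\|a\|_E.\tag{1}$$

We need a simple principle.

**(R)** If $F$ is a reflexive Banach space, $1<u<\infty$, and $p_1,p_2,\dots$ are continuous seminorms on $F$, then $\{x\in F:\|x\|^u+\sum p_j(x)^u<\infty\}$ is a reflexive Banach space.

Indeed, this space is the closed diagonal in the $\ell_u$-sum of the renormings $(2^{-j}\|x\|^u+p_j(x)^u)^{1/u}$ of $F$.

Apply (R) twice, starting from $\ell_2$. It shows that $E$ is reflexive. Hence $E$ is order continuous, and the coordinate vectors form a $1$-unconditional basis. By Lemma 1(a), the formula $(Pa)(i)=P_{k(i)}a(i)$ defines a projection on $E$ with $\|P\|\le87$.

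**Lemma 3.** *Fix a level $k$, a weight $\omega$ of that level, and an infinite set $B$ of indices of level $k$. Let $(b_i)_{i\in B}$ be bounded in $E$ and coordinatewise null, with $\|\omega b_i(i)\|\le\alpha$. Then there is a constant $C$ with the following property. Whenever $(k_\ell,\omega_\ell)=(k,\omega)$ and $n_0\in\mathbb N$, there is an $\ell$-special sequence of subsets $A_j$ of $B$, with $n_j=|A_j|\ge n_0$, such that*
$$\Big\|\sum_jn_j^{-3/4}\sum_{i\in A_j}b_i\Big\|_E\le8^\ell\alpha+C4^\ell .$$

*Proof.* We start with two observations. First, if $a$ is supported on at most $K$ blocks, all of index at least $K^4$, then
$$\|a\|_E\le2\|a\|_\circ.\tag{2}$$
Indeed, in a special sequence the first set meeting the support contributes at most $\|a\|_\circ$. The later sets are disjoint and have at least $K^4$ elements each. Together they contribute at most $K^{-1}\sum\|a(i)\|\le\|a\|_\circ$. So $N_\ell(a)\le2\|a\|_\circ$ for all $\ell$, and (2) follows.

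Second, let $\beta$ be a decreasing nonnegative sequence, let $n\in\mathbb D$, and let $\beta^{(n)}$ repeat each term of $\beta$ exactly $n$ times. Then $\nu_t(n^{-3/4}\beta^{(n)})$ equals $\nu_{t/n}(\beta)$ for $t\ge n$, and $(t/n)^{3/4}\beta_1$ for $t<n$. Hence
$$\|n^{-3/4}\beta^{(n)}\|_\circ\le2\|\beta\|_\circ.\tag{3}$$

We may pass to infinite subsets of $B$. After perturbations of total norm at most $1$, we may assume that the $b_i$ are supported on successive finite intervals of blocks $\Delta_i$, with $i\in\Delta_i$. We may also assume that $b_i^*\to\beta$ pointwise. Then $\|\beta\|_\circ<\infty$, so $\beta_h\to0$.

Choose $K_i\to\infty$ so slowly that
$$K_i^4\le\min\Delta_i,\qquad \sum_{h\le K_i}|b_i^*(h)-\beta_h|\to0.$$
Let $b_i^K$ be the restriction of $b_i$ to its $K$ largest blocks. We estimate three parts of $b_i$ separately.

*The flat part.* Put $c_i=b_i-b_i^{K_i}$. Then $\nu_1(c_i)\to0$, so $\nu_t(c_i)\to0$ for every $t$. Also $\sum_t\nu_t(c_i)<\infty$ for every $i$. After passing to a subsequence, there are disjoint sets $D_i\subset\mathbb D$ with
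$$\sum_i\sum_{t\notin D_i}\nu_t(c_i)\le1.$$
Let $A\subset B$ be finite and put $c=\sum_{i\in A}c_i$. Each size $t$ lies in at most one $D_i$, and the sizes in a special sequence are distinct. Therefore
$$\|c\|_\circ\le1+\Big(\sum_{i\in A}\|c_i\|_\circ^4\Big)^{1/4},\qquad N_\ell(c)\le1+\Big(\sum_{i\in A}N_\ell(c_i)^2\Big)^{1/2}.$$
It follows that
$$\Big\|\sum_{i\in A}c_i\Big\|_E\le C_1|A|^{1/2}.\tag{4}$$

*The middle part.* By dominated convergence, $\tau_K=\|(\beta_h)_{h>K}\|_\circ$ tends to $0$. Fix $K$ and $n\in\mathbb D$. In the next three displays, $A\subset B$, $|A|=n$ and $\min A\to\infty$. For $K'>K$, estimates (2) and (3) give
$$\limsup\Big\|n^{-3/4}\sum_{i\in A}(b_i^{K'}-b_i^K)\Big\|_E\le4\tau_K .$$
By (2) we also have $\limsup_i\|b_i^{K_i}-b_i^{K'}\|_E\le2\tau_{K'}$. Letting $K'\to\infty$ yields
$$\limsup\Big\|n^{-3/4}\sum_{i\in A}(b_i^{K_i}-b_i^K)\Big\|_E\le4\tau_K.\tag{5}$$
In the same way, (3) gives
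$$\limsup\Big\|n^{-3/4}\sum_{i\in A}b_i^K\Big\|_\circ<C_2:=2\|\beta\|_\circ+1.\tag{6}$$

*The main part.* Now fix $\ell$, put $m=m_\ell$, and choose $K$ with $4\tau_K<1/m$. We are free to increase $n_0$. Choose $n_1,A_1,n_2,A_2,\dots,n_m,A_m$ in turn, with $n_j\in\Sigma(\ell;A_1,\dots,A_{j-1})$ and $n_j\ge n_0$. Take $A_j\subset B$, of size $n_j$, so far out that the norms in (5) and (6) are below $1/m$ and $C_2$ respectively. Put
$$y_j=n_j^{-3/4}\sum_{i\in A_j}b_i^K,\qquad y=\sum_jy_j .$$
The middle parts contribute at most $1$ to the norm in the lemma. By (4), so do the flat parts if $n_0$ is large. It remains to estimate $y$.

Since $y_j$ has at most $Kn_j$ nonzero blocks, each of norm at most $C_3n_j^{-3/4}$,
$$\nu_t(y_j)\le C_3K\min(t/n_j,n_j/t)^{1/4}.$$
For $n=2^{h^2}$, let $D(n)=\{2^g:|g-h^2|<h\}\subset\mathbb D$. These sets are disjoint, and $n\in D(n)$. If $n_0$ is large, then
$$\sum_j\sum_{t\notin D(n_j)}\nu_t(y_j)\le1.\tag{7}$$
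Hence $\|y\|_\circ\le1+C_2m^{1/4}=1+C_24^\ell$.

Let $(A_h')$ be any $\ell'$-special sequence. By (7), the terms $\nu_{A'_h,\omega_{\ell'}}(y_j)$ with $|A'_h|\ne n_j$ have sum at most $1$. If $|A_h'|=n_j$, then $\ell'=\ell$, $h=j$, and the two sequences agree before position $j$. So every such term except the last has $A_j'=A_j$, and it equals
$$n_j^{-1}\sum_{i\in A_j}\|\omega b_i^K(i)\|\le\alpha .$$
The last such term is at most $C_2$. Thus $N_{\ell'}(y)\le1$ for $\ell'\ne\ell$, and $N_\ell(y)\le1+C_2+16^\ell\alpha$. This proves the lemma. ∎

## 4. Proof of Theorem B

Put $E_0=E$. For $0<\theta<1$, let $E_\theta=[E,\ell_2]_\theta$ be the complex interpolation space. It is uniformly convex because $\ell_2$ is [CR]. By [C], its norm is
$$\|a\|_{E_\theta}=\inf\{\|g\|_E^{1-\theta}\|h\|_2^\theta:\ g,h\ge0,\ |a|\le g^{1-\theta}h^\theta\}.$$
The coordinate vectors form a $1$-unconditional basis of $E_\theta$, and $\|P\|_{E_\theta\to E_\theta}\le87^{1-\theta}$.

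Fix $\theta\in[0,1)$. We shall show that $PE_\theta$ is not isomorphic to a Banach lattice. Taking $\theta$ close to $1$ then proves Theorem B. The case $\theta=0$ is used in Theorem A.

Throughout the rest of the paper, $\mathcal U$ denotes a free ultrafilter on the set of indices of a given level $k$.

**Proposition 4.** *For every operator $T$ on $E_\theta$, every bounded sequence $(a_i)$ in $E_\theta$, and every weight $\omega$ of level $k$,*
$$\lim_{\mathcal U}\|\omega^{1-\theta}(Ta_i)(i)\|\le2\|T\|\lim_{\mathcal U}\|\omega^{1-\theta}a_i(i)\|.$$

*Proof.* Pass to a subsequence along which both quantities converge to their $\mathcal U$-limits. Subtracting a weak limit, or a norm-null sequence, does not change these limits. So we may assume that the $a_i$ are disjointly supported. It suffices to prove $\alpha'\le2\|T\|\alpha$ whenever $\alpha>0$ and, for all $i$ in an infinite set $B$,
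$$\|\omega^{1-\theta}a_i(i)\|\le\alpha,\qquad \|\omega^{1-\theta}(Ta_i)(i)\|\ge\alpha'.$$

On block $i$, put $h_i=\omega^{1-\theta}|a_i|/\alpha$ and $g_i=h_i/\omega$. Off that block, use the factorization that defines the norm. We obtain $g_i,h_i\geq0$, supported in the support of $a_i$, with
$$|a_i|\le\alpha g_i^{1-\theta}h_i^\theta,\qquad\sup_i\|g_i\|_E<\infty,\qquad\|\omega g_i(i)\|\le1,\qquad\|h_i\|_2\le2 .$$
Let $(A_j)$ be an $\ell$-special sequence given by Lemma 3 for $(g_i)$. Put $\kappa=\frac34(1-\theta)+\frac12\theta$ and
$$x=\sum_jn_j^{-\kappa}\sum_{i\in A_j}\epsilon_ia_i .$$
By disjointness, $\|x\|_{E_\theta}\le2\alpha(8^\ell+C4^\ell)^{1-\theta}16^{\ell\theta}$.

On the other hand, (1) and Hölder's inequality give, for every $a\in E_\theta$,
$$\sum_jn_j^{\kappa-1}\sum_{i\in A_j}\|\omega^{1-\theta}a(i)\|\le32^{\ell(1-\theta)}16^{\ell\theta}\|a\|_{E_\theta}.$$
Apply this to $a=Tx$ and average over the signs. Every seminorm $p$ satisfies $\mathbb E\,p(\sum_h\epsilon_hw_h)\ge p(w_i)$ for each $i$. So the average of the left side is at least $m_\ell\alpha'$. Hence
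$$\alpha'\le2\|T\|\alpha(1+C2^{-\ell})^{1-\theta}.$$
Let $\ell\to\infty$ through the indices with $(k_\ell,\omega_\ell)=(k,\omega)$. ∎

Let $T_i$ be the $i$-th diagonal block of $T$, an operator on $H_{k(i)}$. By Proposition 4, the rule
$$\lim_{\mathcal U}a_i(i)\mapsto\lim_{\mathcal U}(Ta_i)(i)$$
is a well-defined operator $\psi_{\mathcal U}(T)$ on $H_k$. Clearly $\psi_{\mathcal U}$ is an algebra homomorphism, $\psi_{\mathcal U}(T)=\lim_{\mathcal U}T_i$, and $\psi_{\mathcal U}(P)=P_k$. Proposition 4 and Lemma 2 give
$$\|\psi_{\mathcal U}(T)\|\le2\|T\|,\qquad\|[q,\psi_{\mathcal U}(T)]\|\le\frac{12\|T\|}{(1-\theta)\sqrt k}.\tag{8}$$

Suppose that $PE_\theta$ is isomorphic to a Banach lattice. Being separable and reflexive, this lattice is an order continuous function lattice on a probability space $(\Xi,\lambda)$ [LT2, Theorem 1.b.14]. Transfer its band projections to $PE_\theta$ and compose them with $P$. We get projections $M_A$ on $E_\theta$, additive and multiplicative in $A$, with the following properties:

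* $M_\Xi=P$, and $M_A$ has rank one when $A$ is an atom;
* $M_A\to0$ strongly as $\lambda(A)\to0$;
* $\|\sum\pm M_{A_n}\|\le C_0$ for all finite partitions $(A_n)$ of $\Xi$.

**Claim.** *For each $k$ there are an ultrafilter $\mathcal U$ and a finite partition $(A_n)$ such that every nonzero $F_n=\psi_{\mathcal U}(M_{A_n})$ has rank one.*

*Proof.* The $F_n$ are mutually annihilating idempotents with sum $P_k$. Choose $\mathcal U$ and the partition so that the number of nonzero $F_n$ is maximal. Take an infinite set $B$ of indices of level $k$ along which $(M_{A_n})_i\to F_n$ for all $n$. Suppose that $F_1$ has rank at least two.

Let $D\subset A_1$. Every cluster point of $((M_D)_i)_{i\in B}$ has the form $\psi_{\mathcal U'}(M_D)$ with $B\in\mathcal U'$. By maximality, it is $0$ or $F_1$. In particular, $(M_D)_i\to0$ along $B$ when $D$ is an atom.

Choose $\eta>0$ so that the distance from $F_1$ to the operators of rank at most one exceeds $10\eta$. The closed sets
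$$\{D:\operatorname{dist}((M_D)_i,\{0,F_1\})\le\eta\text{ for all }i\in B,\ i\ge j\},\qquad j\in\mathbb N,$$
cover the measure algebra of $A_1$. By Baire's theorem, one of them, say the $j$-th, contains a ball with some centre $D_0$ and radius $\delta>0$.

Let $\lambda(D)<\delta$, $i\in B$ and $i\ge j$. Since $M_D=M_{D_0\cup D}-M_{D_0\setminus D}$, the operator $(M_D)_i$ lies within $2\eta$ of $\{0,\pm F_1\}$. So either its norm is at most $2\eta$, or its distance from the operators of rank at most one exceeds $8\eta$.

For fixed $i$, split $D$ into finitely many pieces $D'$, each of which is an atom or satisfies $\|(M_{D'})_i\|\le2\eta$. Add the pieces one at a time. The dichotomy shows inductively that the norm never exceeds $2\eta$. Thus $\|(M_D)_i\|\le2\eta$ for all these $i$, and therefore $(M_D)_i\to0$ along $B$.

Finally, $A_1$ is a finite disjoint union of atoms and sets of measure less than $\delta$. Hence $F_1=0$, a contradiction. ∎

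We now have rank-one idempotents $F_1,\dots,F_d$ with sum the identity of $G_k$. Put $S_\epsilon=\sum\epsilon_nF_n$. By (8), these involutions of $G_k$ are bounded by $2C_0$ and commute with $\tilde q$ up to $O(k^{-1/2})$, with a constant independent of $k$. By Lemma 1(b), for large $k$ the operator
$$\Theta=\mathbb E\,S_\epsilon\tilde qS_\epsilon=\sum_nF_n\tilde qF_n$$
satisfies $\|\Theta-\Pi\|<1/10$. Along the segment from $\Pi$ to $\Theta$, all eigenvalues stay within $1/10$ of $\{0,1\}$. So $\Theta$ has exactly $d+1$ eigenvalues near $1$, counted with multiplicity.

But $\Theta$ is the direct sum of the $d$ matrices $(\operatorname{tr}(F_n\tilde q_{ab}))_{a,b\le3}$. Each has trace $1$, because $\sum_a\tilde q_{aa}=I$. So each has exactly one eigenvalue near $1$, and $\Theta$ has exactly $d$. This contradiction proves Theorem B. ∎

## 5. The symmetric space

### Auxiliary Lorentz spaces

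Let $5/4\le r\le4/3$ and $\sigma_j=4^{-16^j}$. From now on, $g^*$ denotes the decreasing rearrangement of a function $g$. On an arbitrary measure space, define
$$\|g\|_{Z_r}^r=\frac12\|g\|_r^r+\frac12\sum_{j\ge1}\frac{2^{-j}}{\sigma_j}\int_0^{\sigma_j}g^*(u)^r\,du=\int_0^\infty (g^*)^r\,d\varphi,$$
where
$$\varphi(u)=\frac u2+\frac12\sum_{j\ge1}2^{-j}\min(1,u/\sigma_j).$$
The function $\varphi$ is concave, $\varphi(1)=1$, and $\varphi(u)\ge cu^{1/8}$ for $u\le1$. Define the associate norm
$$\|h\|_{Y_r}=\sup\Big\{\int_0^\infty h^*g^*:\ \|g\|_{Z_r(0,\infty)}\le1\Big\}.$$
Indicators of sets of measure one have norm one in both spaces. Since $g^*\le\varphi^{-1/r}\|g\|_{Z_r}$, we have, with absolute constants,
$$\|h\|_{Y_r}\le C\int_0^\infty h^*(u)\min(u^{-1/8},u^{-3/4})\,du\le C'\|h\|_p\qquad(p=\tfrac32,2,3).\tag{9}$$
Write $h^{[K]}=h\,1_{\{1/K\le|h|\le K\}}$. Estimating the large values in $L_{3/2}$ and the small values in $L_3$ gives
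$$\|h-h^{[K]}\|_{Y_r}\le CK^{-1/3}\quad\text{when }\|h\|_2\le1.\tag{10}$$

**Lemma 5.** *On any measure space, every infinite-dimensional closed subspace $F$ of $Z_r$ contains a copy of $\ell_r$.*

*Proof.* Call the measure $\lambda$. We may assume that $F$ is separable and $\lambda$ is $\sigma$-finite.

The definition embeds $Z_r$ in an $\ell_r$-sum of normed spaces, each with a norm dominated by a multiple of $\|\cdot\|_r$. If $F$ contains a normalized sequence tending to $0$ in $L_r$, a gliding hump argument in this sum gives $\ell_r$.

Otherwise the norms of $Z_r$ and $L_r$ are equivalent on $F$. If a normalized sequence in $F$ tends to $0$ locally in measure, then a subsequence is almost disjoint in $L_r$, and again we get $\ell_r$.

In the remaining case there are $c>0$ and a set $A$ of finite measure with $\int_A|g|\ge c\|g\|$ for all $g\in F$. Let $n=16^j$. Dvoretzky's theorem gives normalized $g_1,\dots,g_n\in F$ with $\|\sum\xi_hg_h\|\le2\sqrt n$ for all choices $\xi$ of fourth roots of unity. Partition $A$ into $4^n$ sets $A_\xi$ on which $\operatorname{Re}(\xi_hg_h)\ge|g_h|/2$ for every $h$.

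We have $\int_0^tg^*\le t\varphi(t)^{-1/r}\|g\|$ and $\varphi(4^{-n})\ge n^{-1/4}/2$. Taking $t=\lambda(A_\xi)+4^{-n}$, we obtain
$$\frac{cn}2\le\sum_\xi\int_{A_\xi}\Big|\sum_h\xi_hg_h\Big|\le4n^{3/4}(\lambda(A)+1).$$
This is impossible for large $n$. ∎

### Definition of $X$

For each level $k$, choose distinct exponents $r(v)\in[5/4,4/3]$ for $v\in V_k$. Number the coordinates $s=(i,v)$ of $E$ by the positive integers, and identify each $s$ with its number. Put $t_s=2^{-s^2}$ if $\Omega=[0,1]$, and $t_s=2^{s^2}$ otherwise. For $x\in L_2(\Omega)$, define
$$\rho_s(x)=t_s^{1/2}\,\|x^*(t_s\,\cdot)\|_{Y_{r(v)}},\qquad\rho(x)=(\rho_s(x))_s,\qquad\|x\|_X^2=\|x\|_2^2+\|\rho(x)\|_E^2 .$$
Let $X$ be the space on which this norm is finite. Each $\rho_s$ is a symmetric norm: it is the $Y_{r(v)}$-norm of $t_s^{1/2}x$ when the measure on $\Omega$ is divided by $t_s$. So $\|\cdot\|_X$ is a symmetric norm.

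The intervals $(t_su/2,t_su)$ are disjoint, so $\sum_st_sx^*(t_su)^2\le2\|x\|_2^2/u$. By (9) and Minkowski's inequality, $\|\rho(x)\|_{\ell_2}\le C\|x\|_2$. Hence each $\nu_t\circ\rho$ is a continuous seminorm on $L_2$. Two applications of (R) show that $X$ is a reflexive Banach space. It is therefore order continuous and separable. For $\Omega=\mathbb N$, the unit vectors form a $1$-symmetric basis.

By (9),
$$\rho_s(x)\le C\min\big(t_s^{1/6}\|x\|_3,\ t_s^{-1/6}\|x\|_{3/2}\big).\tag{11}$$
Summing over $s$ gives $L_{3/2}\cap L_3\subset X$ and $\|1_A\|_X\le C|A|^{1/2}$. The latter estimate implies $L_{2,1}\subset X$.

Choose disjoint sets $I_s\subset\Omega$ with $|I_s|=t_s$. We arrange that the complement $\Omega'$ of their union has positive measure, and infinite measure if $\Omega$ does. Put
$$u_s=t_s^{-1/2}1_{I_s},\qquad Ja=\sum_sa_su_s,\qquad Rx=\Big(\int xu_s\Big)_s .$$
Then $\rho_s(u_s)=1$ and $|(Rx)_s|\le\rho_s(x)$. By (11), $\rho_s(u_{s'})\le C2^{-(s+s')/6}$ for $s'\ne s$. Thus
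$$\rho_s(Ja-a_su_s)\le C2^{-s/6}\|a\|_\infty.\tag{12}$$
It follows that $J:E\to X$ and $R:X\to E$ are bounded, and $RJ=I$. So $\hat P=JPR$ is a projection on $X$. Put
$$W=\operatorname{ran}\hat P,\qquad X_1=\ker\hat P .$$

By Section 4, $W\simeq PE$ is not isomorphic to a lattice. In particular, $W\not\simeq X$. The space $X_1$ contains the complemented subspace of functions supported on $\Omega'$, which is isomorphic to $X$. It remains to prove that $X_1\not\simeq X$.

### Operators on $X$

For an index $i$ and a weight $\omega$, both of level $k$, define the seminorm
$$p_{i,\omega}(x)=\|\omega\,\rho(x)(i)\|=\Big(\sum_{v\in V_k}\omega(v)^2\rho_{i,v}(x)^2\Big)^{1/2}.$$

**Proposition 6.** *For every operator $T$ on $X$ and every bounded sequence $(x_i)$ in $X$,*
$$\lim_{\mathcal U}p_{i,\omega}(Tx_i)\le\|T\|\lim_{\mathcal U}p_{i,\omega}(x_i).$$

*Proof.* Suppose that $\|x_i\|\le1$, $p_{i,\omega}(x_i)\le\alpha$ and $p_{i,\omega}(Tx_i)\ge\alpha'$ for all $i$ in an infinite set $B$. We must show that $\alpha'\le\|T\|\alpha$.

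Pass to a subsequence along which $\rho(x_i)\to a$ coordinatewise and $\|x_i^{[K]}\|_2^2\to c_K$ for each integer $K$. Then $a\in E$, and $c_K$ increases to a limit $c\le1$. As in (10), $\rho_s(x_i-x_i^{[K]})\le C_sK^{-1/3}$, where $C_s$ depends only on $s$.

For fixed $K'$, the functions $x_i^{[K']}$ are bounded in $L_{3/2}\cap L_3$. By (11), the sequences $\rho(x_i^{[K']})$ therefore have a common summable majorant. For $K'>K$, dominated convergence gives
$$\limsup_i\|x_i^{[K']}-x_i^{[K]}\|_X^2\le c-c_K+\big\|\big(\min(a_s,C_sK^{-1/3})\big)_s\big\|_E^2 .$$
The right side does not depend on $K'$. It tends to $0$ as $K\to\infty$, because $E$ is order continuous.

Given $\eta>0$, we can thus fix $K$ and then choose $K_i\to\infty$ so slowly that the functions
$$x_i'=x_i^{[K]},\qquad x_i''=x_i-x_i^{[K_i]}$$
satisfy $\|x_i-x_i'-x_i''\|_X\le\eta$ for all large $i\in B$. Discard the other indices.

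The vectors $b_i=\rho(x_i'')$ are bounded in $E$ and coordinatewise null, and $\|\omega b_i(i)\|\le\alpha$. Let $(A_j)$ be an $\ell$-special sequence given by Lemma 3, and put
$$x=\sum_jn_j^{-3/4}\sum_{i\in A_j}\epsilon_i(x_i'+x_i'').$$
Since $L_{3/2}$ and $L_3$ both have type $3/2$,
$$\mathbb E\Big\|\sum_{i\in A_j}\epsilon_ix_i'\Big\|_X\le C(K)\,n_j^{2/3}.$$
Also $\mathbb E\|\sum_{i\in A_j}\epsilon_ix_i''\|_2\le n_j^{1/2}$. Both exponents are less than $3/4$. So, taking $n_0$ large and using subadditivity of $\rho$, we get
$$\mathbb E\|x\|_X\le8^\ell\alpha+C4^\ell+1 .$$
Apply (1) to $\rho(Tx)$ and average over the signs, as in Proposition 4. This gives
$$256^\ell(\alpha'-\eta\|T\|)\le32^\ell\|T\|(8^\ell\alpha+C4^\ell+1).$$
Let $\ell\to\infty$ and then $\eta\to0$. ∎

## 6. Proof of Theorem A

### The limit space

Fix a level $k$ and an ultrafilter $\mathcal U$. Consider the bounded sequences $(x_i)$ in $X$, indexed by the $i$ of level $k$. For $v\in V_k$, let $\mathcal Y_v$ be the Hausdorff completion of this vector space under the seminorm $\lim_{\mathcal U}\rho_{i,v}(x_i)$. Let $\mathcal Y=\bigoplus_v\mathcal Y_v$ be the $\ell_2$-sum. Write $[x_i]\in\mathcal Y$ for the image of a sequence under the diagonal map.

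**Lemma 7.** (a) *The elements $[x_i]$ are dense in $\mathcal Y$.*

(b) *For $v\neq w$, every operator from $\mathcal Y_v^*$ to $\mathcal Y_w^*$ is strictly singular.*

*Proof.* (a) Call a sequence *$v$-simple* if it is a finite linear combination of sequences $(t_{i,v}^{-1/2}1_{A_i})_i$ with $\sup_i|A_i|/t_{i,v}<\infty$. Such a sequence is bounded in $X$. Its image in $\mathcal Y_w$ is zero for $w\ne v$. This follows from (11), since $|\log(t_{i,v}/t_{i,w})|\to\infty$.

It suffices to show that the $v$-simple sequences are dense in $\mathcal Y_v$. Let $\|x_i\|_X\le1$. For the measure $|\cdot|/t_{i,v}$, the function $h_i=t_{i,v}^{1/2}x_i$ has $L_2$-norm at most $1$. By (10), it is approximated in $Y_{r(v)}$ by $h_i^{[K]}$, uniformly in $i$. The function $h_i^{[K]}$ is bounded by $K$, and its support has measure at most $K^2$. Rounding its values to a fixed fine finite net gives the required approximation.

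(b) The sequences of sets $(A_i)$ used above form a Boolean ring. It carries the finitely additive measure $\lim_{\mathcal U}|A_i|/t_{i,v}$. By Stone's theorem, this ring is the ring of compact open subsets of a locally compact space. By compactness, the measure extends there to a countably additive measure $\lambda$. Every element of the ring can be halved in measure, so $\lambda$ is nonatomic. For $\Omega=\mathbb N$, the halving uses $t_{i,v}\to\infty$.

A $v$-simple sequence corresponds to a simple function $h$ over this ring. The rescaled rearrangements of its terms converge to $h^*$ in $L_2$ along $\mathcal U$. So its norm in $\mathcal Y_v$ is $\|h\|_{Y_{r(v)}}$.

These simple functions are dense in $L_2(\lambda)$. By (9), every functional on $\mathcal Y_v$ is therefore given by some $g\in L_2(\lambda)$, and its norm is
$$\sup\Big\{\Big|\int gh\,d\lambda\Big|:\ h\in L_2(\lambda),\ \|h\|_{Y_{r(v)}}\le1\Big\}=\|g\|_{Z_{r(v)}} .$$
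The equality is the Lorentz–Luxemburg identity $Z_r''=Z_r$ [BS, Chapters 1–2], applied on the nonatomic $\sigma$-finite support of $g$.

Thus $\mathcal Y_v^*$ embeds isometrically in $Z_{r(v)}(\lambda)$. By Lemma 5, each of its infinite-dimensional closed subspaces contains $\ell_{r(v)}$. Since $\ell_{r(v)}$ and $\ell_{r(w)}$ are totally incomparable, (b) follows. ∎

By Proposition 6 and Lemma 7(a), the formula $\Phi(T)[x_i]=[Tx_i]$ defines a unital homomorphism from the operators on $X$ to the operators on $\mathcal Y$. Moreover, $\|\omega\Phi(T)\omega^{-1}\|\le\|T\|$ for every weight $\omega$. Lemma 2 gives
$$\|\Phi(T)\|\le\|T\|,\qquad\|[q,\Phi(T)]\|\le6\|T\|/\sqrt k.\tag{13}$$

Define $\iota:H_k\to\mathcal Y$ by $\iota e_v=[u_{i,v}]$. This is a unit vector of $\mathcal Y_v$. So $\iota$ is an isometry, and it commutes with multiplication by functions on $V_k$. Define a contraction $\pi:\mathcal Y\to H_k$ by $\pi[x_i]=\lim_{\mathcal U}(Rx_i)(i)$. Then $\pi\iota=I$.

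By (12), $[Ja_i]=\iota(\lim_{\mathcal U}a_i(i))$ for every bounded sequence $(a_i)$ in $E$. Hence
$$\Phi(\hat P)=\iota P_k\pi.\tag{14}$$

### The index

Suppose that $X_1\simeq X$. Then there are operators $U$ and $L$ on $X$ with
$$LU=I,\qquad UL=I-\hat P .$$
All implied constants below are independent of $k$. Put $\mathbf U=\Phi(U)$. By (14), the map
$$S:\mathcal Y\oplus G_k\to\mathcal Y,\qquad S(y,g)=\mathbf Uy+\iota g,$$
is an isomorphism, with inverse $y\mapsto(\Phi(L)y,P_k\pi y)$. Both $\|S\|$ and $\|S^{-1}\|$ are $O(1)$. In particular, $\mathbf U$ is Fredholm and
$$\operatorname{ind}\mathbf U=-d.\tag{15}$$

For $g\in G_k^3$, we have $qg-\Pi g=[q,P_k]g+(\tilde q-\Pi)g$. By Lemmas 1 and 2, its norm is $O(k^{-1/2})\|g\|$. Together with (13), this shows that the projection
$$q'=S(q\oplus\Pi)S^{-1}$$
on $\mathcal Y^3$ satisfies $\|q'-q\|=O(k^{-1/2})$.

Fix $k$ so large that $qq'$ is invertible on $\operatorname{ran}q$ and $q'q$ is invertible on $\operatorname{ran}q'$. Then $q$ maps $\operatorname{ran}q'$ isomorphically onto $\operatorname{ran}q$. Therefore
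$$qS:\operatorname{ran}q\oplus\operatorname{ran}\Pi\to\operatorname{ran}q$$
is an isomorphism. Since $\Pi$ has rank $d+1$, the operator $q\mathbf U$ on $\operatorname{ran}q$ has index $-(d+1)$.

The map $y\mapsto(z_ay)_{a\le3}$ identifies $\mathcal Y$ with $\operatorname{ran}q$. Its inverse is $(y_a)\mapsto\sum\bar z_ay_a$. Under this identification, $q\mathbf U$ becomes
$$\mathbf U'=\sum_{a=1}^3\bar z_a\mathbf Uz_a,\qquad\text{so}\qquad\operatorname{ind}\mathbf U'=-(d+1).\tag{16}$$

Write $\mathbf U$ and $\mathbf U'$ as matrices with respect to the finite sum $\mathcal Y=\bigoplus_v\mathcal Y_v$. They have the same diagonal entries, because $\sum_a|z_a|^2=1$. By Lemma 7(b), $(\mathbf U-\mathbf U')^*$ is strictly singular. Strictly singular perturbations preserve the Fredholm index (Kato; see [LT1, Proposition 2.c.10]). Hence $\mathbf U$ and $\mathbf U'$ have the same index, which contradicts (15) and (16).

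Thus $X_1\not\simeq X$, and Theorem A is proved. ∎

### Proof of Corollary C

Take $\Omega=[0,1]$. For $\tau\le1$, the definition of $Z_r$ gives $\|g^*(\tau\,\cdot)\|_{Z_r}\le\tau^{-1/r}\|g\|_{Z_r}$. By duality, the dilation $h\mapsto h(\cdot/\tau)$ has norm at most $\tau^{1-1/r}\le\tau^{1/5}$ on $Y_r$. So it has norm at most $\tau^{1/5}$ on $X$.

Thus $\alpha_X\ge1/5$, and $M(X)\supset L_{5,1}$ by [A, Theorem 1.6]. The nonprimary space $X$ therefore satisfies the first hypothesis. By reflexivity, $X'=X^*$ is also nonprimary, and it satisfies the second. ∎

I do not know whether every uniformly convex space with a symmetric basis is primary.
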